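# Rank one versus almost full rank is NP-hard

Claude

*Autonomous unpublished manuscript*

## Abstract

Fix a finite field $\mathbb F_q$ and $\varepsilon>0$. We prove that it is NP-hard to distinguish a linear space of $N\times N$ matrices that contains a matrix of rank one from a space whose nonzero matrices all have rank greater than $N^{1-\varepsilon}$. The exponent is optimal. Over a fixed field, NP-hardness was previously known for constant gaps. The reduction is deterministic and does not use the PCP theorem. We deduce that, for $\mathbb F_{q^m}$-linear rank-metric codes, minimum distance and decoding are hard already at rank two, with a polynomial gap.

## 1. Introduction

Throughout, $F=\mathbb F_q$ is a fixed finite field. For a linear space $S\subseteq F^{N\times N}$, let $d(S)$ be the least rank of a nonzero matrix in $S$, with $d(0)=\infty$. The *promise rank problem* with gap $g$ is to distinguish $d(S)=1$ from $d(S)>g$, given a basis of $S$. All gap statements concern sufficiently large dimensions.

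### Previous results

The best bounds we know over fixed fields are due to Guruswami, Ren and Tang [GRT], who build on work of Khot and Saket. They rule out polynomial-time algorithms for the following gaps.

| Assumption | $q$ even | any $q$ |
|---|---|---|
| $\mathrm P\ne\mathrm{NP}$ | any constant | any constant |
| NP is not in quasipolynomial time | $2^{(\log N)^{1-\varepsilon}}$ | $(\log N)^{1-\varepsilon}$ |
| NP is not in subexponential time | $N^{c/\log\log N}$ | $c\log N/\log\log N$ |

To obtain gap $r$ from an instance with $n$ variables, they use matrices of size $n^{O(\log r)}$ for even $q$ and $n^{O(r)}$ in general. In the different regime of large prime fields, Hair and Sahai [HS] obtain a logarithmic gap and apply it to witness encryption.

There has also been recent progress on hardness of approximation in the Hamming metric [O, SVP]. Such results transfer to matrix spaces by placing codewords on the diagonal. As [GRT] point out, this embedding does not give the rank-one promise.

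For $\mathbb F_{q^m}$-linear codes, Gaborit and Zémor [GZ] proved that minimum rank distance and decoding are hard under randomized reductions. Deterministic reductions were found recently in [Gab] and by Gandikota, Jha and Venkitesh [GJV], who also obtain every constant approximation factor. In these reductions the rank threshold grows with the instance.

### New results

**Theorem 1.** There is a deterministic algorithm that takes a system $\mathcal Q$ of quadratic equations over $F$ in $n\ge2$ variables and an integer $r\ge1$, and runs in time polynomial in $|\mathcal Q|$, $n$ and $r$. It outputs a linear space $S\subseteq F^{N\times N}$, where
$$r<N=O_q\big(n^4\,r\log^2(nr)\big),$$
such that:

- if $\mathcal Q$ has a solution in $F^n$, then $d(S)=1$;
- otherwise, $d(S)>r$.

**Corollary 2.** For every fixed $q$ and $0<\varepsilon<1$, distinguishing $d(S)=1$ from $d(S)>N^{1-\varepsilon}$ is NP-hard under deterministic many-one reductions. Under the Exponential Time Hypothesis (ETH), no polynomial-time algorithm distinguishes $d(S)=1$ from $d(S)>N/\log^7N$.

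No matrix has rank above $N$, so this determines the hardness exponent of the problem over every fixed finite field.

The rank of a word in $\mathbb F_{q^m}^L$ is the dimension of the $F$-span of its coordinates. Write $d(C)$ for the least rank of a nonzero word of a code $C$. In the next theorem, the field $\mathbb F_{q^m}$ is part of the input.

**Theorem 3.** Fix $q$ and $0<\varepsilon<1/4$. For $\mathbb F_{q^m}$-linear codes $C$ of length $L$, with $m=O(L^4)$:

1. It is NP-hard, under deterministic many-one reductions, to distinguish $d(C)\le2$ from $d(C)>L^{1/4-\varepsilon}$.
2. Unless $\mathrm P=\mathrm{NP}$, no polynomial-time algorithm, given $C$ and a word within rank distance $2$ of $C$, always finds a codeword within rank distance $L^{1/4-\varepsilon}$ of that word.

The constant $2$ cannot be lowered. Indeed, $d(C)=1$ exactly when $C\cap F^L\ne0$. A word $y\notin C$ is at distance one from $C$ exactly when $\mu y-v\in C$ for some $\mu\in\mathbb F_{q^m}^*$ and $v\in F^L$. Both conditions can be tested by linear algebra over $F$.

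### The method

One step of our proof parallels the mechanism that Gadouleau and Yan use to construct rank-metric covering codes [GY, §§IV-A, V-C]. A word of rank $\rho$ lies in an *elementary* subspace of dimension $\rho$, meaning one with a basis over the ground field. A maximum rank distance code of redundancy $\rho$ is complementary to every such subspace. Moreover, elementary subspaces are compatible with embedding the alphabet in a larger field.

Complementarity says that, once its elementary subspace is fixed, a word can be recovered from its syndrome by inverting a $\rho\times\rho$ matrix. We prove a version over a rational function field in which the inverse has small degree (Lemma 7). Thus *a low-rank word with a low-degree syndrome consists of low-degree rational functions*. We then choose an alphabet, inside a larger field, that contains nonzero low-degree rational elements only if $\mathcal Q$ is solvable (Lemmas 5 and 6).

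Several ingredients come from elsewhere. Lemma 4 is a classical property of the Cartier operator. Reducing partial fractions modulo an irreducible polynomial is the device behind Goppa codes. The zero count in Lemma 7 is the folded-Wronskian argument of Guruswami and Kopparty [GK], which we apply at many scales at once. The plan of obtaining a polynomial gap by algebraic reconstruction is inspired by [O]. All of these lemmas are proved below.

We use Shoup's theorem [Sh] that an irreducible polynomial of any given degree over a fixed finite field can be constructed deterministically, in time polynomial in the degree.

## 2. Encoding quadratic equations by additive equations

Let $K=\mathbb F_{q^n}$, with $F$-basis $\theta_1,\dots,\theta_n$ and algebraic closure $\overline K$. Put $x_0=1$, and write each equation of $\mathcal Q$ as
$$\sum_{a,b=0}^n Q_{ab}\,x_ax_b=0 .$$

The elements $1,X,\dots,X^{q-1}$ form a basis of $\overline K(X)$ over its subfield of $q$-th powers, $\overline K(X^q)$. Every $f\in\overline K(X)$ therefore has a unique expansion
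$$f=\sum_{s=0}^{q-1}X^sf_s^{\,q},\qquad f_s\in\overline K(X). \tag{1}$$

**Lemma 4.** If $f_{q-1}=f$ in (1), then $f$ is a finite sum $\sum_\alpha w_\alpha/(X-\alpha)$, with $\alpha\in\overline K$ and $w_\alpha\in F$.

*Proof.* The map $\mathcal C:f\mapsto f_{q-1}$ is additive and satisfies $\mathcal C(g^qf)=g\,\mathcal C(f)$. For $0\le s<q$, the value $\mathcal C((X-\alpha)^s)$ is $1$ if $s=q-1$, and $0$ otherwise. Hence, for $w\in\overline K$ and $k\in\mathbb Z$,
$$\mathcal C\big(w(X-\alpha)^{k-1}\big)=
\begin{cases}w^{1/q}(X-\alpha)^{k/q-1}&\text{if }q\mid k,\\ 0&\text{otherwise.}\end{cases}$$

The partial fraction expansion of $f$ consists of terms $wX^{k-1}$ with $k\ge1$ and terms $w(X-\alpha)^{k-1}$ with $k\le0$. If some term has $k\neq0$, then a term with the largest $|k|$ cannot occur in $\mathcal C(f)$. Since $\mathcal C(f)=f$, every term has $k=0$. Comparing coefficients now gives $w^{1/q}=w$, so $w\in F$. ∎

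Introduce unknowns $f_{ab}$, $g_{abs}$ and $c_b$, for $0\le a,b\le n$ and $0\le s\le q-2$. There are
$$e=q(n+1)^2+(n+1)$$
of them. Let $\Sigma$ be the following system, imposed for all $a,b$ and all equations $Q$ of $\mathcal Q$:
$$f_{ab}=X^{q-1}f_{ab}^{\,q}+\sum_{s=0}^{q-2}X^sg_{abs}^{\,q}, \tag{2}$$
$$Xf_{0b}-\sum_{a=1}^n\theta_af_{ab}=c_b,\qquad c_b^{\,q}=c_b, \tag{3}$$
$$f_{ab}=f_{ba},\qquad \sum_{a,b=0}^nQ_{ab}f_{ab}=0. \tag{4}$$
Every equation is $F$-linear in the unknowns. Its coefficients lie in $K[X]$ and have degree at most $q-1$.

**Lemma 5.**

(a) If $\mathcal Q$ is solvable, then $\Sigma$ has a nonzero solution $z=y/(X-\alpha)$, where $\alpha\in K$ and the entries of $y\in K[X]^e$ have degree at most one. Its coordinate $c_0$ equals $1$.

(b) If $\mathcal Q$ is not solvable, then the only solution of $\Sigma$ in $K(X)^e$ is zero.

*Proof.* (a) Let $x$ solve $\mathcal Q$. Put $\alpha=\sum_{a=1}^n\theta_ax_a$, and let $\beta\in K$ satisfy $\beta^q=\alpha$. Set
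$$f_{ab}=\frac{x_ax_b}{X-\alpha},\qquad g_{abs}=\frac{x_ax_b\,\beta^{q-1-s}}{X-\alpha},\qquad c_b=x_b .$$
Equations (3) and (4) are immediate. The right side of (2) is
$$x_ax_b\,\frac{X^{q-1}+\alpha X^{q-2}+\dots+\alpha^{q-1}}{X^q-\alpha^q}=\frac{x_ax_b}{X-\alpha}.$$

(b) Take a nonzero solution of $\Sigma$. Some $f_{ab}$ is nonzero: otherwise (3) gives $c_b=0$ for all $b$, and (2), by uniqueness in (1), gives $g_{abs}=0$ for all $a,b,s$.

By (2) and Lemma 4, each $f_{ab}$ is a sum of simple poles with residues in $F$. Choose a pole $\alpha\in\overline K$ of one of them. Let $w_{ab}\in F$ be the residue of $f_{ab}$ at $\alpha$. The matrix $(w_{ab})$ is nonzero and symmetric. Each $c_b$ is constant because $c_b^q=c_b$. Taking residues in (3) therefore gives
$$\alpha\,w_{0b}=\sum_{a=1}^n\theta_aw_{ab}\qquad(0\le b\le n). \tag{5}$$

Suppose $w_{00}=0$. The $\theta_a$ are independent over $F$, so (5) with $b=0$ gives $w_{a0}=0$ for all $a$. By symmetry, $w_{0b}=0$ for all $b$. Then (5) forces the whole matrix to vanish, a contradiction.

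We may therefore put $x_a=w_{a0}/w_{00}\in F$, so that $x_0=1$. Equation (5) with $b=0$ gives $\alpha=\sum_{a\ge1}\theta_ax_a$. Substitute this into (5) and compare coefficients of $\theta_a$ to obtain
$$w_{ab}=x_aw_{0b}=w_{00}\,x_ax_b .$$
This also holds for $a=0$. Taking residues in (4) shows that $x$ solves $\mathcal Q$. ∎

We now move to a finite field. Given an integer $h\ge1$, put $T=q(h+1)$, and let $E=K(\xi)$ have degree $T$ over $K$. Define
$$U=\{u\in E^e:\ u\text{ satisfies }\Sigma\text{ with }X\text{ replaced by }\xi\}.$$
This is an $F$-linear subspace of $E^e$.

**Lemma 6.** Suppose that $\mathcal Q$ is not solvable. Let $u\in U$ have the form $A(\xi)/\Delta(\xi)$, where $A\in K[X]^e$, $0\ne\Delta\in K[X]$, and all these polynomials have degree at most $h$. Then $u=0$.

*Proof.* Substitute $A/\Delta$ into an equation of $\Sigma$, move all terms to one side, and multiply by $\Delta^q$. The result is a polynomial over $K$ of degree at most $qh+q-1<T$. It vanishes at $\xi$, so it is zero. Thus $A/\Delta$ solves $\Sigma$ over $K(X)$, and Lemma 5(b) gives $A=0$. ∎

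## 3. Parity checks with low-degree inverses

Let $J$ be the least positive integer with $2^J>2nrJ$, and set
$$D=2^J,\qquad h=2JD .$$
Then $J=O(\log(nr))$, and minimality of $J$ gives
$$2nrJ<D\le4nrJ. \tag{6}$$
Assume for now that $\gamma\in K^*$ has multiplicative order at least $2rD$.

Let $\mathcal P$ be the $F$-space of polynomials in $F[X]$ of degree less than $D$. For each *scale* $1\le j\le J$, put
$$Z_j(X)=\prod_{k=0}^{2^j-1}\big(X-\gamma^{2rk}\big).$$
For $0\le l<2r$ and $P\in\mathcal P$, define
$$H_{j,l}(P)=P(\gamma^lX)\bmod Z_j(X).$$
The map $H_{j,l}$ is $F$-linear. Its values are polynomials over $K$ of degree less than $2^j$.

**Lemma 7.** Let $P_1,\dots,P_\rho\in\mathcal P$ be linearly independent over $F$, where $1\le\rho\le r$. There are pairs $(j_1,l_1),\dots,(j_\rho,l_\rho)$ such that
$$\det\big(H_{j_s,l_s}(P_i)\big)_{1\le s,i\le\rho}\ne0
\qquad\text{and}\qquad
\sum_{s=1}^\rho2^{j_s}\le h .$$

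*Proof.* The statement is unaffected by a change of basis over $F$. We may therefore assume that the $P_i$ are monic and have distinct degrees $b_i<D$. Consider
$$W(X)=\det\big(P_i(\gamma^lX)\big)_{0\le l<\rho,\ 1\le i\le\rho}.$$
The coefficient of $X^{b_1+\dots+b_\rho}$ in $W$ is the Vandermonde determinant of the distinct elements $\gamma^{b_i}$. Hence $W\ne0$, and $\deg W<\rho D$.

Let $R_j$ be the $2r\times\rho$ matrix $(H_{j,l}(P_i))_{l,i}$. Write its rank over $K(X)$ as $\rho-t_j$. We claim that
$$t_j<D/2^j. \tag{7}$$

At a root $\gamma^{2rk}$ of $Z_j$, the matrix $R_j$ takes the value $(P_i(\gamma^{2rk+l}))_{l,i}$, which therefore has rank at most $\rho-t_j$. Fix $a$ with $0\le a\le2r-\rho$. Rows $a,\dots,a+\rho-1$ of this evaluated matrix form the matrix defining $W$, evaluated at $y=\gamma^{2rk+a}$.

So the matrix defining $W$ has corank at least $t_j$ at $y$. Invertible row operations over $K$ then make $t_j$ of its rows divisible by $X-y$. Hence $W$ vanishes to order at least $t_j$ at $y$.

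As $k$ and $a$ vary, the exponents $2rk+a$ are distinct integers in $[0,2rD)$, so the points $y$ are distinct. Counting zeros gives
$$t_j\,2^j\,(2r-\rho+1)\le\deg W<\rho D .$$
Since $2r-\rho+1>\rho$, this proves (7). In particular, $t_J=0$. Put $t_0=\rho$, so that (7) also holds for $j=0$.

Now select rows greedily, treating the scales $j=1,\dots,J$ in order. At scale $j$, add rows of $R_j$, keeping the selected rows independent over $K(X)$, until their span contains every row of $R_j$.

Before scale $j$, at least $\rho-t_{j-1}$ rows have been selected. So at most $t_{j-1}$ rows are added at that scale. Since $t_J=0$, we finish with $\rho$ independent rows. By (7),
$$\sum_{s=1}^{\rho}2^{j_s}\le\sum_{j=1}^Jt_{j-1}2^j\le2JD=h. \qquad ∎$$

The top scale alone would give the bound $\rho D$ in place of $h$, and so only a gap of $N^{1/2-\varepsilon}$. Using all the scales gives the optimal exponent.

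## 4. Proof of Theorem 1

**Setting up the fields.** Take $J,D,h$ as in Section 3, and put $T=q(h+1)$.

If $q^n\le(2rD)^2$, solve $\mathcal Q$ by exhaustive search. Output the span of a rank-one matrix or of the identity matrix, as appropriate, of size $r+1$.

Otherwise, use [Sh] to construct $E=F(\xi)$ of degree $nT$ over $F$. Find $K\subseteq E$ as the kernel of the $F$-linear map $y\mapsto y^{q^n}-y$. Then $\xi$ has degree $T$ over $K$. Fewer than $(2rD)^2$ elements of $K^*$ have order less than $2rD$. Testing $(2rD)^2$ distinct nonzero elements therefore finds a suitable $\gamma$.

**The matrix space.** After choosing $F$-bases, an element of $E^e\otimes_F\mathcal P$ is a matrix over $F$ with $N=enT$ rows and $D$ columns. Define $F$-linear syndrome maps
$$\sigma_{j,l}:E^e\otimes_F\mathcal P\to E^e,\qquad
\sigma_{j,l}(u\otimes P)=H_{j,l}(P)(\xi)\cdot u .$$
Let $E_j=\{A(\xi):A\in K[X],\ \deg A<2^j\}$. The output is
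$$S=\big\{M\in U\otimes_F\mathcal P:\ \sigma_{j,l}(M)\in E_j^{\,e}\ \text{ for all }1\le j\le J,\ 0\le l<2r\big\}.$$

All the conditions are explicit and $F$-linear, so Gaussian elimination computes a basis of $S$ in polynomial time. Since $r<D\le N$, we can append zero columns to make the matrices square. By (6),
$$N=en\,q\,(2JD+1)=O_q\big(n^4r\log^2(nr)\big).$$

**Completeness.** Suppose that $\mathcal Q$ is solvable, and take $z$ and $\alpha$ from Lemma 5(a). Since $\xi\notin K$, the vector $z(\xi)$ is defined. It lies in $U$, and it is nonzero because $c_0=1$.

Consider the $2rJ$ conditions $H_{j,l}(P)(\alpha)=0$ on $P\in\mathcal P$. Each is an equation in $K$, so together they amount to $2nrJ<D$ homogeneous linear equations over $F$. Choose a nonzero solution $P$.

Every $H_{j,l}(P)$ is divisible by $X-\alpha$. Hence $H_{j,l}(P)\,z$ is a vector of polynomials of degree less than $2^j$. The rank-one matrix $z(\xi)\otimes P$ therefore lies in $S$.

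**Soundness.** Suppose that $\mathcal Q$ is not solvable and that $M\in S$ has rank $\rho$, with $1\le\rho\le r$. Write
$$M=\sum_{i=1}^\rho u_i\otimes P_i,$$
where $u_1,\dots,u_\rho\in U$ are independent over $F$, and so are $P_1,\dots,P_\rho\in\mathcal P$.

Choose pairs $(j_s,l_s)$ by Lemma 7. Put $B_{si}=H_{j_s,l_s}(P_i)$ and $\Delta=\det B$. Then $\Delta\ne0$ and $\deg\Delta\le h<T$, so $\Delta(\xi)\ne0$.

Since $M\in S$, there are vectors $A_s\in K[X]^e$, with entries of degree less than $2^{j_s}$, such that
$$\sum_{i=1}^\rho B_{si}(\xi)\,u_i=A_s(\xi)\qquad(1\le s\le\rho).$$
Apply Cramer's rule in each of the $e$ coordinates. It gives $u_1=A(\xi)/\Delta(\xi)$, where each entry of $A\in K[X]^e$ is the determinant of a matrix whose $s$-th row has degree less than $2^{j_s}$. These determinants have degree at most $h$. Lemma 6 now gives $u_1=0$, a contradiction. Hence $d(S)>r$. ∎

If the computed space is zero, we may replace it by the span of the identity matrix. So we can assume from now on that $S\neq0$.

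**Proof of Corollary 2.** Encode a 3-CNF formula as follows. Impose $x_i^2=x_i$ for each variable. For each clause, let $\ell_1,\ell_2,\ell_3$ be the affine forms that indicate falsity of its literals. Introduce a new variable $y$, and impose $y=\ell_1\ell_2$ and $y\ell_3=0$. The resulting number $n$ of unknowns is the number of variables plus the number of clauses.

For the first claim, choose an integer $c$ with $(c+5)(1-\varepsilon)\le c$, and take $r=n^c$. For large $n$ we have $N\le n^{c+5}$, and so $N^{1-\varepsilon}\le r$.

For the second claim, fix $\delta>0$ and take $r=2^{\lceil\delta n\rceil}$. Then $N=O(n^6r)$ and $\log_2N\ge\delta n$, so $N/\log^7N\le r$ for large $n$. A polynomial-time distinguisher would decide the formula in time $2^{O(\delta n)}\operatorname{poly}(n)$, where the constant in the exponent does not depend on $\delta$. By the sparsification lemma [IPZ], ETH excludes time $2^{\delta_0n}$ for some $\delta_0>0$, even when $n$ counts both variables and clauses. Taking $\delta$ small gives a contradiction. ∎

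## 5. Codes that are linear over the extension field

We embed the columns of our matrices in a larger field and take the linear span over that field. This can create new words of low rank. We control them by using a Sidon set of exponents, as in constructions of Sidon spaces [RRT].

**Proposition 8.** Given a nonzero space $S\subseteq F^{N\times N}$ of dimension $k$, one can construct in deterministic polynomial time an $\mathbb F_{q^m}$-linear code $C$ of length $k+N$, with $m=O(N^4)$, such that:

(a) if $d(S)=1$, then $d(C)\le2$;

(b) $d(S)\le\binom{d(C)+1}{2}$.

*Proof.* Put $a_i=i+2Ni^2$ for $1\le i\le N$. A difference $a_i-a_{i'}$ determines $i-i'$ by reduction modulo $2N$, and then determines $i^2-i'^2$. So a nonzero difference determines the pair $(i,i')$. Consequently, two distinct translates of $\{a_1,\dots,a_N\}$ share at most one element.

Let $m=Na_N+1$ and $\mathbb F_{q^m}=F(\tau)$. Let $\mathbf t(X)$ be the row vector $(X^{a_1},\dots,X^{a_N})$. For a basis $M_1,\dots,M_k$ of $S$, define
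$$C=\Big\{\Big(y,\ \mathbf t(\tau)\sum_{i=1}^ky_iM_i\Big):\ y\in\mathbb F_{q^m}^k\Big\}.$$

(a) Choose $y\in F^k$ such that $\sum_iy_iM_i=uv^{\mathsf T}\ne0$, with $u,v\in F^N$. Every coordinate of the corresponding codeword lies in the $F$-span of $1$ and $\mathbf t(\tau)u$.

(b) Put $d=d(C)$. The claim is trivial if $d\ge N$, so assume $d<N$. Take a codeword of rank $d$. Its first block $y$ has some rank $\rho$ with $1\le\rho\le d$. A rank decomposition of $y$ gives
$$\sum_iy_iM_i=\sum_{j=1}^\rho\lambda_jB_j,$$
where the $\lambda_j\in\mathbb F_{q^m}$ are independent over $F$, and so are the $B_j\in S$.

The second block of the codeword has rank at most $d$. It therefore annihilates a subspace $V\subseteq F^N$ of codimension at most $d$:
$$\sum_{j=1}^\rho\lambda_j\,\mathbf t(\tau)B_jv=0\qquad(v\in V).$$

Consider the vectors $(\mathbf t(X)B_jv)_{j\le\rho}\in F[X]^\rho$, for $v\in V$. The determinant of any $\rho$ of them vanishes at $\tau$ and has degree at most $\rho a_N<m$, so it is zero. These vectors thus span a proper subspace of $F(X)^\rho$. Hence there are $p_1,\dots,p_\rho\in F[X]$, not all zero, such that
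$$\mathbf t(X)\Big(\sum_jp_jB_j\Big)v=0\qquad(v\in V). \tag{8}$$

The polynomial matrix $\sum_jp_jB_j$ is nonzero, because the $B_j$ are independent. Choose a basis of the $F$-span of the $p_j$ whose members have distinct degrees. Expanding in this basis and discarding zero terms, we can write
$$\sum_jp_jB_j=\sum_{j=1}^{s}p'_jB'_j,$$
where $1\le s\le d$, the $p'_j$ are nonzero and have distinct degrees, and $0\ne B'_j\in S$.

By the property of translates above, the $sN$ polynomials $p'_jX^{a_i}$ have at least $sN-\binom s2$ distinct degrees. The space of $F$-linear relations among them therefore has dimension at most $\binom s2$. By (8), the vector $(B'_1v,\dots,B'_sv)$ is such a relation for every $v\in V$. Thus $\dim B'_1V\le\binom d2$, and
$$d(S)\le\operatorname{rank}B'_1\le\binom d2+d=\binom{d+1}2. \qquad ∎$$

**Proof of Theorem 3.** Apply Proposition 8 to the instances of Corollary 2. The length satisfies $N\le L\le2N^2$. If $d(S)=1$, then $d(C)\le2$. If $d(S)>N^{1-\varepsilon}$, then for large $N$,
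$$d(C)>\sqrt2\,N^{(1-\varepsilon)/2}-1>L^{1/4-\varepsilon}.$$
This proves part 1.

For part 2 we use the standard reduction from minimum distance to decoding [GMSS]. Let $w_1,\dots,w_k$ be a basis of $C$. For each $i$, run the supposed decoder, cut off at its time bound, on the word $w_i$ and the code spanned by the other basis vectors. Subtracting any codeword it returns from $w_i$ gives a nonzero word of $C$.

Suppose that $C$ has a nonzero word of rank at most two. Scaling preserves rank, so we may assume that one of its coefficients in this basis equals $1$. The corresponding call satisfies the decoder's promise, and yields a nonzero word of $C$ of rank at most $L^{1/4-\varepsilon}$. If instead $d(C)>L^{1/4-\varepsilon}$, no call can yield such a word. The decoder would therefore solve the problem in part 1. ∎

## 6. Scope

Equation (2) has degree $q$, so the reduction does not cover exponentially large prime fields or characteristic zero. The exponent in Corollary 2 and the rank $2$ in Theorem 3 are optimal. We do not claim that the exponent $1/4$ in Theorem 3 is optimal.
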